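\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\M}{\operatorname{M}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\CSSC}{\operatorname{CSSC}}
\newcommand{\TS}{\operatorname{TS}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title[An elliptic $q$-TSPP theorem]{Symmetries of plane partitions: Character formulas and an elliptic $q$-TSPP theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach parameters to the lattice strips of a hexagon, and show that the resulting weighted counts of its cyclically symmetric, cyclically symmetric self-complementary, and totally symmetric lozenge tilings are given by characters of classical groups. For self-complementary tilings we extend Stanley's theorem to three families of parameters. From the totally symmetric case we deduce an elliptic product formula for totally symmetric plane partitions. At nome zero this is the $q$-TSPP theorem, which thus receives a short proof that uses no computer.
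\end{abstract}

\maketitle

\section{Introduction}

By MacMahon's theorem \cite{MacM}, the plane partitions in an $a\times b\times c$ box, or equivalently the lozenge tilings of a hexagon of sides $a,b,c,a,b,c$, are counted by a simple product. So is each of their ten symmetry classes (see \cite{And}\cite{Sta}\cite{Kup}\cite{AndV}\cite{Ste} and the survey \cite{Kra}). This is what motivates Ciucu's work on the symmetry classes of hexagons with a shamrock removed. In \cite{Ciu} he treats the self-complementary class, by enlarging the family of regions until an induction becomes possible.

The five classes that do not involve rotation by $120^\circ$ are explained by representation theory: they come from characters of classical groups \cite{Pro}\cite{Sta}\cite{KupSC}. The other five were first enumerated by evaluating determinants and Pfaffians. The last formula to be proved was the $q$-TSPP conjecture of Andrews and Robbins,
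\begin{equation}
\sum_{\pi}q^{|\pi/S_3|}=\prod_{1\le i\le j\le k\le n}\frac{1-q^{i+j+k-1}}{1-q^{i+j+k-2}},
\label{eaa}
\end{equation}
where $\pi$ runs over the totally symmetric plane partitions in a cube of side $n$, and $|\pi/S_3|$ is the number of orbits of unit cubes of $\pi$. Okada \cite{Oka} reduced it to a determinant evaluation, which Koutschan, Kauers and Zeilberger \cite{KKZ} established by a very large computer calculation. As far as we know, no proof by hand has been given.

In this paper we keep the hexagon and enlarge the family of weights. With one free parameter for each orbit of lattice strips, three of the cyclic classes turn out to be given by characters (Theorem \ref{ta}). In particular, totally symmetric plane partitions give an irreducible character of $\mathfrak{so}_{2n+1}$. The same weights apply to the self-complementary class (Theorem \ref{tb}).

Our main result, Theorem \ref{tc}, is an elliptic generalization of \eqref{eaa}. The character formula allows us to express the totally symmetric count through counts of \emph{unrestricted} tilings of hexagons, and for elliptic weights the latter are known \cite{BGR}. We use neither \eqref{eaa} nor its case $q=1$.

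Several of our ingredients come from earlier work. The weights are Kenyon's isoradial weights \cite{Ken}; two-family versions appear in \cite{MPP}. Determining a partition function from its symmetry, degree and special values is the method of Izergin and Korepin. Lemma \ref{lb} is a multi-parameter form of the link between tilings and monomial ideals \cite{CN}. Splitting the determinant of a hexagon according to its symmetries goes back to Kuperberg \cite{Kup4}, and factorizations of characters like \eqref{edd} are studied in \cite{CK}\cite{AB}.

\section{Statement of main results}

Let $H_{n_1,n_2,n_3}$ be the lattice hexagon of sides $n_1,n_2,n_3,n_1,n_2,n_3$, and read the index $r$ modulo 3. The lattice lines parallel to the sides $n_r$ cut it into $n_{r+1}+n_{r+2}$ \emph{strips}, which form \emph{family} $r$. Order the strips in each family so that the three directions of increase make angles of $120^\circ$ with one another. In any tiling, each strip of family $r$ contains exactly $n_r$ lozenges. Set
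\begin{equation*}
\an{x}=\frac{\sin x}{\sin(\pi/3)},\qquad w(x)=\an{x+\pi/3},\qquad d(x)=\frac{w(2x)}{w(-x)}=2\sin(x+\pi/6).
\end{equation*}
Give each strip a parameter. A lozenge is the intersection of a strip of some family $r$ with a strip of family $r+1$. If their parameters are $x$ and $y$, in this order, the lozenge has weight $w(x-y)$. The weight of a tiling is the product of the weights of its lozenges, and $\M(H)$ is the total weight of the tilings of $H$. \emph{When we count tilings invariant under a group, we take one factor for each orbit of lozenges.} If all parameters are 0, all weights are 1.

In the regular hexagon $H_{n,n,n}$, number the strips of each family $-n,\dotsc,-1,1,\dotsc,n$, and give strip $i$ the parameter $x_i$ in all three families. The lozenge in strip $i$ of family $r$ and strip $j$ of family $r+1$ has \emph{label} $(i,j)$. Rotation by $120^\circ$ preserves labels. The central symmetry sends $(i,j)$ to $(-i,-j)$, and the reflections in the three long diagonals send it to $(-j,-i)$. The lozenges bisected by these diagonals are those with labels $(i,-i)$. We define three weighted counts.
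\begin{itemize}
\item $\CS_n$ counts the tilings invariant under rotation by $120^\circ$. All $2n$ parameters are free.
\item $\CSSC_n$, for $n$ even, counts the tilings invariant under rotation by $60^\circ$. Here $x_{-i}=x_i$.
\item $\TS_n$ counts the totally symmetric tilings, those invariant under the reflections in the long diagonals. Here $x_{-i}=-x_i$, and an orbit with label $(i,-i)$ has weight $d(x_i)$ instead of $w(2x_i)$.
\end{itemize}

Normalize the Schur functions by
\begin{equation*}
S_\lambda(x_1,\dotsc,x_N)=e^{-\ii\lambda_1(x_1+\dots+x_N)}s_\lambda(e^{2\ii x_1},\dotsc,e^{2\ii x_N}).
\end{equation*}
Let $E_r$ be the increasing list of integers $0<e\le r$ with $e\equiv r\pmod 2$ and $3\nmid e$. Both $E_{3n-1}$ and $E_{3n-2}$ have $n$ elements. With $1\le j,k\le n$, set
\begin{equation*}
\delta_n=\det(\sin(2j-1)x_k),\qquad
\chi_n=\frac{\det(\sin ex_k)_{e\in E_{3n-1}}}{\delta_n},\qquad
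\psi_n=\frac{\det(\sin ex_k)_{e\in E_{3n-2}}}{\delta_n}.
\end{equation*}
By Weyl's formula, $\chi_n$ is the irreducible character of $\mathfrak{so}_{2n+1}$ of highest weight $(\frac n2,\frac n2-1,\frac n2-1,\frac n2-2,\frac n2-2,\dotsc)$.

\begin{theo}
\label{ta}
We have
\begin{align}
\CS_n&=3^{-n(n-1)/2}\,S_{(n,n-1,n-1,\dotsc,1,1,0)}(x_{-n},\dotsc,x_{-1},x_1,\dotsc,x_n),\label{eba}\\
\CSSC_{2m}&=3^{-m(m-1)}\,S_{(m-1,m-1,\dotsc,1,1,0,0)}(x_1,\dotsc,x_{2m})^2,\label{ebb}\\
\TS_n&=3^{-\lfloor (n-1)^2/4\rfloor}\,\chi_n(x_1,\dotsc,x_n).\label{ebc}
\end{align}
\end{theo}

\noindent\textsc{Remark 1.} When all $x_i=0$, Weyl's dimension formula gives the enumerations of Andrews \cite{And}, Kuperberg \cite{Kup} and Stembridge \cite{Ste}. The two Schur functions are known from the six-vertex model for alternating sign matrices and their half-turn symmetric class \cite{Str}\cite{OkaASM}. Thus \eqref{ebb} extends to all $2m$ spectral parameters the fact that this class is equinumerous with pairs of $m\times m$ alternating sign matrices.

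\medskip
Write $\M_\odot$ for the weighted count of centrally symmetric tilings. In the next result the three families have independent parameters.

\begin{theo}
\label{tb}
Give the strips of $H_{n_1,n_2,n_3}$ arbitrary parameters. If those of family $r$ are $y_1,\dotsc,y_L$, give family $r$ of $H_{2n_1,2n_2,2n_3}$ the parameters $y_L,\dotsc,y_1,y_1,\dotsc,y_L$. Then
\begin{equation*}
\M_\odot(H_{2n_1,2n_2,2n_3})=\M(H_{n_1,n_2,n_3})^2.
\end{equation*}
\end{theo}

We now turn to the elliptic formula. Let $|p|<1$ and $q=e^\eta$, and set
\begin{equation*}
\theta(z)=\prod_{k\ge0}(1-p^{3k}z)(1-p^{3k+3}/z),\qquad [m]=q^{-m/2}\theta(q^m),\qquad f(m)=q^{-m/6}\theta(pq^m).
\end{equation*}
In a totally symmetric tiling of $H_{n,n,n}$, give an orbit of lozenges with label $(i,j)$ the weight $f(i-j)$ if $j\ne-i$, and $f(2i)/f(-i)$ if $j=-i$. Let $W_n$ be the resulting weighted count.

\begin{theo}
\label{tc}
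For all $n\ge0$ we have
\begin{equation}
W_n=\prod_{1\le i<j\le n}f(i+j-n-1)\prod_{1\le i\le j\le k\le n}\frac{[i+j+k-1]}{[i+j+k-2]}.
\label{ebd}
\end{equation}
For $p=0$ this is \eqref{eaa}.
\end{theo}

\noindent\textsc{Remark 2.} For $n=1$, \eqref{ebd} reads $f(2)/f(-1)+f(-2)/f(1)=[2]/[1]$, which is already a three-term theta function identity.

\section{Proof of Theorem \ref{ta}}

Say that a function of $x$ has \emph{degree} $n$ if it is a homogeneous polynomial of degree $n$ in $\cos x$ and $\sin x$. Such a function is determined by its values at $n+1$ points distinct modulo $\pi$. Each of our three groups acts freely on the strips, and a strip contains $n$ lozenges. Hence the left hand sides of \eqref{eba}--\eqref{ebc} have degree $n$ in each parameter (with $n=2m$ in \eqref{ebb}). So do the right hand sides.

We will repeatedly use $w(x+\pi/3)=w(-x)$, and the following \emph{corner rule}. Suppose two outermost strips, of families $r$ and $r+1$, meet at a corner of a hexagon and have parameters $x$ and $x+\pi/3$. Then the corner lozenge has weight 0, and its absence forces all the lozenges along the two adjacent sides. There is one forced lozenge in each strip of family $r+2$. If that strip has parameter $y$, the lozenge has weight $w(y-x)$.

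\subsection*{Wedges}
The long diagonals cut $H_{n,n,n}$ into six triangles, which we call \emph{wedges}. In a wedge, let $C_1,\dotsc,C_n$ be the strips parallel to the outer side. Let $A_1,\dotsc,A_n$ and $B_1,\dotsc,B_n$ be those of the next two families. All are numbered starting from the center. Give them arbitrary parameters $c_k$, $a_i$ and $b_j$. The unit triangles of the wedge are
\begin{equation*}
U_{ij}=A_i\cap B_j\cap C_{i+j-1}\quad(i+j\le n+1),\qquad D_{ij}=A_i\cap B_j\cap C_{i+j}\quad(i+j\le n).
\end{equation*}
With $k=i+j$, the lozenges formed by $D_{ij}$ with $U_{i+1,j}$, $U_{i,j+1}$ and $U_{ij}$ have weights $w(b_j-c_k)$, $w(c_k-a_i)$ and $w(a_i-b_j)$.

The triangles $U_{k1}$ lie along one side of the wedge, which we call left, and the $U_{1k}$ along the right side. For $S,T\subset\{1,\dotsc,n\}$, let $Z(S,T)$ be the weighted count of tilings of the wedge with the $U_{k1}$, $k\in S$, and the $U_{1k}$, $k\in T$, removed. It is 0 unless $|S|+|T|=n$, and we set it to 0 if $1\in S\cap T$.

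Let $V$ be the span of the functions $\varepsilon_k(t)=1/\an{t-c_k}$. By partial fractions, $V$ contains
\begin{equation*}
m_{ij}(t)=\frac{\prod_{l<i}w(t-a_l)\prod_{l<j}w(b_l-t)}{\prod_{l<i+j}\an{t-c_l}},\qquad i+j\le n+1.
\end{equation*}
Set $e_k=m_{k1}$ and $h_k=(-1)^{n-k}m_{1k}$. Let $e_S$ be the exterior product of the $e_k$, $k\in S$, in increasing order, and $h_T$ that of the $h_k$, $k\in T$, in decreasing order. Finally, let
\begin{equation*}
v=\frac{\varepsilon_1\wedge\dots\wedge\varepsilon_n}{\prod_{j<k}\an{c_k-c_j}}.
\end{equation*}
Neither $V$ nor $v$ changes when the $c_k$ are permuted.

\begin{lem}
\label{la}
If $|S|+|T|=n$, then $e_S\wedge h_T=Z(S,T)\,v$.
\end{lem}

{\it Proof.} For $S=\emptyset$ the only tiling pairs each $D_{ij}$ with $U_{i+1,j}$. Its weight is $Z_0=\prod_{j<k}w(b_j-c_k)$. Superimposing on it a tiling counted by $Z(S,T)$ gives non-intersecting paths from the $U_{k1}$, $k\in S$, to the $U_{1l}$, $l\notin T$, and this is a bijection. The steps and their weights are
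\begin{equation}
U_{i+1,j}\to U_{i,j+1}:\ \frac{w(c_{i+j}-a_i)}{w(b_j-c_{i+j})},\qquad
U_{i+1,j}\to U_{ij}:\ \frac{w(a_i-b_j)}{w(b_j-c_{i+j})}.
\label{eca}
\end{equation}
Let $L_{kl}$ be the total weight of the paths from $U_{k1}$ to $U_{1l}$. By the Lindstr\"om--Gessel--Viennot lemma, $Z(S,T)=Z_0\det L_{S,T^c}$.

We have $w(b-c)w(t-a)=w(c-a)w(b-t)+w(a-b)\an{t-c}$, as one checks at $t=c$ and $t=b+\pi/3$. So $m_{i+1,j}$ is the combination of $m_{i,j+1}$ and $m_{ij}$ with the coefficients \eqref{eca}. Hence $e_k=\sum_lL_{kl}m_{1l}$. Now sort the factors of $h_T$ into place, largest index first. The factor $m_{1l}$ passes $n-l$ others, so
\begin{equation*}
e_S\wedge h_T=\det L_{S,T^c}\ m_{11}\wedge\dots\wedge m_{1n}.
\end{equation*}
The function $m_{1k}$ is a combination of $\varepsilon_1,\dotsc,\varepsilon_k$, in which $\varepsilon_k$ has coefficient $\prod_{j<k}w(b_j-c_k)/\an{c_k-c_j}$. Thus $m_{11}\wedge\dots\wedge m_{1n}=Z_0v$. \epf

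{\it Proof of \eqref{eba} and \eqref{ebb}.} Write $c_k=x_{-k}$ and $c'_k=x_k$. A fundamental domain for the rotation by $120^\circ$ consists of two wedges, with parameters $(a,b,c)$ equal to $(c',c',c)$ and $(c,c,c')$. The left side of each is glued to the right side of the other. Using primes for the second wedge, we get
\begin{equation}
\CS_n=\sum_{S,T}Z(S,T)Z'(T,S)\prod_{k\in S}w(c_k-c'_k)\prod_{k\in T}w(c'_k-c_k).
\label{ecb}
\end{equation}
Similarly $\CSSC_n=\sum_SZ(S,S)$, with $a=b=c$.

By checking $t=c$ and $t=t'-\pi/3$ one sees that
\begin{equation*}
w(t-c')w(c-t')+\an{t-c}\an{t'-c'}=w(c-c')w(t-t').
\end{equation*}
Therefore the following sum telescopes:
\begin{equation*}
\sum_{k=1}^nw(c_k-c'_k)\,e_k(t)h'_k(t')=\frac1{w(t-t')}\left(\prod_{k=1}^n\frac{w(t-c'_k)w(c_k-t')}{\an{t-c_k}\an{t'-c'_k}}-(-1)^n\right).
\end{equation*}
This element of $V\otimes V'$ is symmetric in the $c_k$, and symmetric in the $c'_k$. Hence so are its exterior powers $\sum_{|S|=s}\prod_{k\in S}w(c_k-c'_k)\,e_S\otimes h'_S$. The same holds with the wedges interchanged. By Lemma \ref{la} and \eqref{ecb}, $\CS_n$ is symmetric in $x_1,\dotsc,x_n$, and symmetric in $x_{-1},\dotsc,x_{-n}$. Taking $c'=c$ shows in the same way that $\CSSC_n$ is symmetric.

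Next, let $\lambda$ be the partition in \eqref{eba} or \eqref{ebb}, and $\mu$ the previous one of the same kind. We claim that
\begin{equation}
S_\lambda(x,x+\pi/3,y_1,y_2,\dotsc)=S_\mu(y_1,y_2,\dotsc)\prod_l\sqrt3\,w(y_l-x).
\label{ecc}
\end{equation}
The exponents in the numerator of the bialternant $s_\lambda(z_1,z_2,\dotsc)$ are $0,2,3,5,\dotsc$ in the first case and $0,1,3,4,\dotsc$ in the second. Here $z_2=\omega z_1$, with $\omega=e^{2\pi\ii/3}$. Replacing each $z^{e+3}$ by $(z^3-z_1^3)z^e$ makes the numerator block triangular. So $s_\lambda=s_\mu\prod_{l\ge3}(z_l-\omega^2z_1)$, with an extra factor $z_1+z_2$ in the first case. Since $z_1+z_2=-\omega^2z_1=e^{\ii(2x+\pi/3)}$, this is \eqref{ecc}.

Suppose $\{x_n,x_{-n}\}=\{x,x+\pi/3\}$. The corner rule, applied at three alternate corners, forces the whole outer layer of the hexagon. The forced lozenges at the other three corners form an orbit of weight 1. We obtain
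\begin{equation*}
\CS_n=\CS_{n-1}\prod_{0<|l|<n}w(x_l-x).
\end{equation*}
By symmetry, \eqref{ecc} and induction, the two sides of \eqref{eba} agree at the $2n\ge n+1$ points $x_n=x_{-k}\pm\pi/3$. This proves \eqref{eba}.

Both sides of \eqref{ebb} are 1 for $n=2m=2$. Let $n\ge4$ and $x_{n-1}=x_n+\pi/3$, and consider a tiling contributing to $Z(S,S)$. The lozenge $D_{n-1,1}U_{n-1,2}$ has weight 0. This forces the lozenges $D_{n-j,j}U_{n-j+1,j}$ for $2\le j\le n-1$, and then $n\in S$. Hence $D_{n-1,1}U_{n-1,1}$ is forced, and $n-1\notin S$. This in turn forces $D_{i,n-1-i}U_{i,n-i}$ for $1\le i\le n-2$. Multiplying the weights gives
\begin{equation*}
\CSSC_n=\CSSC_{n-2}\prod_{l\le n-2}w(x_l-x_n)^2.
\end{equation*}
As before, the two sides of \eqref{ebb} agree at the $2(n-1)\ge n+1$ points $x_n=x_k\pm\pi/3$. \epf

{\it Proof of \eqref{ebc}.} A fundamental domain is now one wedge, with $c_k=-x_k$ and $a_k=b_k=-c_k$. Thus
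\begin{equation*}
\TS_n=\sum_{S,T}Z(S,T)\prod_{k\in S}d(c_k)\prod_{k\in T}d(-c_k).
\end{equation*}
By Lemma \ref{la}, $\TS_n\cdot v$ is the top degree part of $\Omega\wedge\Omega'$, where
\begin{align*}
\Omega&=(1+d(c_1)e_1)\wedge\dots\wedge(1+d(c_n)e_n),\\
\Omega'&=(1+d(-c_n)h_n)\wedge\dots\wedge(1+d(-c_1)h_1).
\end{align*}

We first show that $\Omega$ is symmetric in the $c_k$. By the addition formula for the sine,
\begin{equation*}
d(c_1)e_1+d(c_2)e_2=\frac{d(t)\,w(c_1+c_2)}{\an{t-c_1}\an{t-c_2}},\qquad
e_1\wedge e_2=w(c_1+c_2)\frac{\varepsilon_1\wedge\varepsilon_2}{\an{c_2-c_1}}.
\end{equation*}
So the product of the first two factors of $\Omega$ is symmetric in $c_1,c_2$, and the other factors clearly are. The same argument applies to $c_k,c_{k+1}$, since $e_k,e_{k+1}$ have the same form as $e_1,e_2$ up to a common factor. The substitution $t\to-t$, $c\to-c$ takes $e_k$ to $(-1)^nh_k$, so $\Omega'$ is symmetric too.

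To find the component of $\Omega$ or $\Omega'$ along $\bigwedge_{k\in I}\varepsilon_k$, we may therefore reorder the indices so that those in $I$ come last. By triangularity only $e_I$, respectively $h_I$, then contributes. The signs in $h_I$ cancel against the reversal of the order, and the components are
\begin{equation*}
\bigwedge_{k\in I}\Bigg(d(\pm c_k)\,\varepsilon_k\prod_{j\text{ before }k}\frac{w(\pm(c_j+c_k))}{\an{c_k-c_j}}\Bigg),
\end{equation*}
with the upper signs for $\Omega$. Multiplying complementary components, we obtain
\begin{multline}
\TS_n=\sum_{I\sqcup J=\{1,\dotsc,n\}}\ \prod_{i\in I}d(c_i)\prod_{j\in J}d(-c_j)
\prod_{\{i,i'\}\subset I}w(c_i+c_{i'})\prod_{\{j,j'\}\subset J}w(-c_j-c_{j'})\\
\times\prod_{i\in I,\,j\in J}\frac{w(c_i+c_j)w(-c_i-c_j)}{\an{c_i-c_j}}.
\label{ecd}
\end{multline}
Interchanging $I$ and $J$ shows that this is invariant under $c\to-c$. So we may write $x$ in place of $c$.

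Let $\zeta_k=2\cos2x_k$, and suppose $x_1+x_2=-\pi/3$. Then only the terms of \eqref{ecd} with $1,2\in J$ survive. We have $w(x_l+x_1)=\an{x_l-x_2}$ and $w(x_l+x_2)=\an{x_l-x_1}$. Hence, whether $l\ge3$ is in $I$ or in $J$, the factors linking $l$ to 1 and 2 multiply to
\begin{equation*}
w(-x_l-x_1)w(-x_l-x_2)=(\zeta_1+\zeta_2+\zeta_l)/3.
\end{equation*}
Also $d(-x_1)d(-x_2)=4\cos x_1\cos x_2=1+\zeta_1+\zeta_2$. Therefore
\begin{equation}
\TS_n=3^{-(n-2)}(1+\zeta_1+\zeta_2)\prod_{l\ge3}(\zeta_1+\zeta_2+\zeta_l)\cdot\TS_{n-2}(x_3,\dotsc,x_n).
\label{ece}
\end{equation}

The character $\chi_n$ satisfies \eqref{ece} without the power of 3. To see this, note that $E_{3n-1}$ consists of $E_{3n-7}+6$ and either $\{1,5\}$ or $\{2,4\}$. In the numerator of $\chi_n$, replace $\sin(e+6)x$ by $(2\cos6x-2\cos6x_1)\sin ex$. This is a unitriangular change, and it makes the matrix block triangular. Now use
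\begin{gather*}
\delta_n=\prod_k\sin x_k\prod_{k<l}(\zeta_l-\zeta_k),\\
2\cos6x_l-2\cos6x_1=(\zeta_l-\zeta_1)(\zeta_l-\zeta_2)(\zeta_1+\zeta_2+\zeta_l).
\end{gather*}
The determinant of the $2\times2$ block, divided by $\delta_2$, is $1+\zeta_1+\zeta_2$ for $\{1,5\}$ and $4\cos x_1\cos x_2$ for $\{2,4\}$. As noted above, these are equal.

Since both sides of \eqref{ebc} are symmetric and invariant under $x\to-x$, they agree by induction at the $2(n-1)$ points $x_1=-x_k\pm\pi/3$. This suffices for $n\ge3$. Finally, $\TS_1=2\cos x_1=\chi_1$, and
\begin{align*}
\TS_2&=2\cos x_1\big(w(x_1+x_2)d(x_2)+w(-x_1-x_2)d(-x_2)\big)+d(x_2)d(-x_2)\\
&=1+\zeta_1+\zeta_2=\chi_2.
\end{align*}
This completes the proof of Theorem \ref{ta}. \epf

\section{Proof of Theorem \ref{tb}, and a factorization identity}

Index the unit triangles of a lattice triangle of side $N$ by the numbers $(i,j,k)$ of the strips containing them, counted from 0. Then $i+j+k=N-1$ (type $U$) or $i+j+k=N-2$ (type $D$). Let the strips carry indeterminates $a_i,b_j,c_k$. For the next lemma, give the lozenges the weights $a_i-b_j$, $b_j-c_k$ and $c_k-a_i$.

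Cut off disjoint corners $i\ge N-n_1$, $j\ge N-n_2$ and $k\ge N-n_3$. Then remove a set $Y$ of $N-n_1-n_2-n_3$ further $U$-triangles with $k=0$, and call the resulting region $R$. Let $P_1=\prod_{i<N-n_1}(t-a_i)$, and define $P_2$ and $P_3$ similarly. To each $U$-triangle attach the polynomial
\begin{equation*}
\mu_{ijk}=\prod_{l<i}(t-a_l)\prod_{l<j}(t-b_l)\prod_{l<k}(t-c_l).
\end{equation*}

\begin{lem}
\label{lb}
Up to sign, the weighted count of tilings of $R$ is the determinant of the coefficients of the $N$ polynomials $t^eP_r$ $(0\le e<n_r)$ and $\mu_y$ $(y\in Y)$.
\end{lem}

{\it Proof.} Let $K$ be the weighted adjacency matrix of the whole triangle, with rows of type $D$ and columns of type $U$. Let $G$ be the matrix whose rows are the coefficient vectors of the $\mu_{ijk}$. The identity
\begin{equation*}
(b-c)(t-a)+(c-a)(t-b)+(a-b)(t-c)=0
\end{equation*}
gives $KG=0$. For a set $X$ of $N$ triangles of type $U$, let $G_X$ be the minor of $G$ on the rows $X$, and $K_X$ the minor of $K$ with the columns $X$ deleted.

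First let $X$ be the row $k=0$. Its complement has a unique tiling, so $K_X=\pm\prod_{i+j\le N-2}(a_i-b_j)$. Evaluating the $\mu_{ij0}$ at $t=a_0,\dotsc,a_{N-1}$ gives a triangular matrix, from which we see that $G_X$ is the same product up to sign. So $K$ and $G$ have full rank, and the columns of $G$ span the kernel of $K$. Their complementary minors are thus proportional up to sign, and $K_X=\pm G_X$ for all $X$.

Now let $X$ consist of $Y$ and of one row of each corner, taken along the boundary of the big triangle. The tiling of the corners is forced. All tilings of $R$ have the same sign in $K_X$, as the bounded faces of its dual graph are hexagons. So $\pm K_X$ is the count for $R$ times the forced weights. By the previous paragraph applied to the corners, $\pm G_X$ is the stated determinant times the same weights. \epf

To return to the weights of Section 2, let a strip of family $r$ and parameter $x$ carry the number $\omega^{-r}e^{2\ii x}$. The differences above become constant multiples of $e^{\ii(x+y)}w(x-y)$. The number of lozenges in each strip, and of each orientation, does not depend on the tiling. So the two counts differ only by a constant, and by a factor $e^{\ii\ell x}$ for each strip of parameter $x$ containing $\ell$ lozenges.

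\medskip
{\it Proof of Theorem \ref{tb}.} The determinant in Lemma \ref{lb} is symmetric in the roots of $P_3$. Hence $\M(H_{n_1,n_2,n_3})$ is symmetric in the parameters of each family. The same is true of $\M_\odot(H_{2n_1,2n_2,2n_3})$. Indeed, fix the lozenges crossing the central lattice line of family $r$, whose weights do not involve this family, and apply the lemma to the part of the hexagon on one side of the line.

We use induction on $n_1+n_2+n_3$. If some $n_r$ is 0, both tilings are unique and the statement is clear. Otherwise, both sides have degree $2n_1$ in a parameter $x$ of family 1. Suppose a parameter of family 2 equals $x+\pi/3$. By symmetry we may move the two strips to a corner. Let $\Pi=\prod_yw(y-x)$, over the $n_1+n_2$ parameters of family 3.

By the corner rule, $\M$ is $\Pi$ times the count with $n_3$ lowered by 1. By the rule at two opposite corners, $\M_\odot$ is $\Pi^2$ times the count with $n_3$ lowered by 1. So the two sides agree. The same argument applies if a parameter of family 3 equals $x-\pi/3$. This gives $2n_1+n_2+n_3>2n_1$ values of $x$. \epf

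We now relate $\TS_n$ to unrestricted tilings. Consider the hexagon $H_{n+1,n+1,n}$, with the strips of families 1 and 2 numbered $-n,\dotsc,n$ (including 0), and those of family 3 numbered $-n-1,\dotsc,n$. Number the strips of $H_{n,n,n+1}$ in the same way, except that family 3 is numbered $-n+1,\dotsc,n$. Give strip $i$ the parameter $x_i$, where $x_0=0$ and $x_{-i}=-x_i$. Denote the two weighted counts by $M_n$ and $M'_n$. Set $\rho_k=\sin3x_k/\sin2x_k$, and write $\doteq$ for equality up to a non-zero constant factor.

\begin{prop}
\label{pa}
For $n\ge1$ we have
\begin{equation}
\left(\frac{\rho_{n+1}\TS_{n+1}}{\TS_{n-1}}\right)^2\doteq\frac{M'_{n+1}\,(M'_n)^3}{M_n^3\,M_{n-1}}.
\label{eda}
\end{equation}
\end{prop}

{\it Proof.} For a hexagon, $Y=\emptyset$ in Lemma \ref{lb}. Consider the linear map sending a triple $(F_1,F_2,F_3)$ of polynomials of degree less than $N$ to $F_1+F_2+F_3$, together with the values of each $F_r$ at the roots of $P_r$. Use for $F_r$ the basis consisting of the $t^e$ with $e<\deg P_r$ and the $t^eP_r$. The matrix is then block triangular. Up to sign, its determinant is the one in Lemma \ref{lb} times the Vandermonde determinants of the three sets of roots.

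Now pass to the polynomials $G_m(t)=\sum_r\omega^{rm}F_r(\omega^{-r}t)$, for $m=0,1,2$. If $e\equiv m\pmod3$, then $t^e$ has the same coefficient in $F_1+F_2+F_3$ as in $G_m$. So, up to a constant, we may drop the component $F_1+F_2+F_3$ and let $G_m$ range over the polynomials with no exponent congruent to $m$. If all three families have a strip of parameter $x$, the three corresponding evaluations can be replaced by those of $G_0,G_1,G_2$ at $e^{2\ii x}$. Let $X=\{e^{2\ii x_k}:-n\le k\le n\}$.

For $M_n$ we have $N=3n+2$, and the spaces for $G_0,G_1,G_2$ have dimensions $2n+1$, $2n+1$, $2n+2$. Each $G_m$ is evaluated on $X$, and one more row comes from strip $-n-1$. The matrix is block triangular, with this row completing the block of $G_2$.

For $M'_n$ we have $N=3n+1$, and the dimensions are $2n$, $2n+1$, $2n+1$. Only two rows come from the strips $-n$. They can be replaced by the evaluations of $G_1$ and $G_2$, each plus a multiple of that of $G_0$. So this matrix is block triangular too.

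Each block divided by its Vandermonde determinant is a Schur function. The exponents of the blocks of size $2n+1$ are $0,1,3,4,\dotsc,3n$, up to a shift or a reflection. As $X$ is invariant under inversion and has product 1, these blocks all give the same function $O_n$. The remaining block gives $A_{n+1}$ for $M_n$ and $A_n$ for $M'_n$, where
\begin{equation*}
A_{n+1}=S_{(n,n,\dotsc,1,1,0,0)}(\pm x_1,\dotsc,\pm x_n,0,x_{n+1})
\end{equation*}
(this is even in $x_{n+1}$, by \eqref{edd} below). Therefore
\begin{equation}
M_n\doteq O_n^2A_{n+1},\qquad M'_n\doteq O_n^2A_n.
\label{edc}
\end{equation}
No factor $e^{\ii\ell x_k}$ can be left over, since all these functions are real for real $x$.

The numerator of $A_{n+1}$ is, up to a constant, the determinant of the values of the functions $\cos ex$ and $\sin ex$, $e\in E_{3n+1}$. Take sums and differences of the rows for $\pm x_k$. The determinant then factors, up to a constant, as
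\begin{equation*}
\det(\sin ex_k)_{1\le k\le n+1}\cdot\det(\cos ex_k)_{0\le k\le n}.
\end{equation*}
The $n$ functions $\sin3x\sin ex$, $e\in E_{3n-2}$, lie in the span of these cosines, and form a basis of its subspace vanishing at 0. So the second factor is a constant multiple of $\psi_n\delta_n\prod_{k\le n}\sin3x_k$. In the same way, the denominator of $A_{n+1}$ is a constant multiple of $\delta_{n+1}\delta_n\prod_{k\le n}\sin2x_k$. This proves the first of the formulas
\begin{equation}
A_{n+1}\doteq\psi_{n+1}\psi_n\,\rho_1\cdots\rho_n,\qquad O_n\doteq\chi_n\psi_n\,\rho_1\cdots\rho_n.
\label{edd}
\end{equation}
The second follows by taking the coefficient of $e^{\ii nx_{n+1}}$. Indeed, this coefficient is $O_n$ in $A_{n+1}$, and it is $\chi_n$ in $\psi_{n+1}$, because $E_{3n+1}=E_{3n-1}\cup\{3n+1\}$.

By \eqref{edc}, the right hand side of \eqref{eda} is a constant times the square of $O_{n+1}A_n/(O_{n-1}A_{n+1})$. By \eqref{edd}, this ratio is a constant times $\rho_{n+1}\chi_{n+1}/\chi_{n-1}$. Now apply \eqref{ebc}. \epf

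\section{Proof of Theorem \ref{tc}}

We begin by identifying the weights at $p=0$.

\begin{lem}
\label{lc}
For $p=0$ we have $W_n=q^{-n(n+1)(n+2)/12}\sum_\pi q^{|\pi/S_3|}$.
\end{lem}

{\it Proof.} Here $f(m)=q^{-m/6}$. Use the wedge in which $A_i$, $B_j$, $C_k$ are the strips numbered $i$, $j$, $-k$. An index $k\in S$ has weight $q^{k/2}$, and an index $l\in T$ has weight $q^{-l/2}$. The tiling with $S=\emptyset$ has weight
\begin{equation*}
\prod_lq^{-l/2}\prod_{j<k}q^{-(j+k)/6}=q^{-n(n+1)(n+2)/12}.
\end{equation*}
The two steps in \eqref{eca} now have weights $q^{(i+j)/2}$ and $q^{j/2}$.

A path from $U_{k1}$ to $U_{1l}$ corresponds to a strict partition $\lambda$ with $l$ parts and $\lambda_1=k$: it visits the $U_{ij}$ with $\lambda_{j+1}<i\le\lambda_j$. The values of $i$ at its steps of the first kind add up to $|\lambda|-k$. The values of $j$ at all its steps add up to $|\lambda|-l$. Including the factor $q^{(k+l)/2}$ from its endpoints, the path has weight $q^{|\lambda|}$.

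Paths $\lambda^{(1)},\lambda^{(2)},\dotsc$, listed from the outside in, are disjoint exactly when $\lambda^{(r+1)}_j\le\lambda^{(r)}_{j+1}$ for all $r,j$. This is the usual encoding of a totally symmetric plane partition $\pi$, in which $\lambda^{(r)}_j$ counts the cubes $(r,r+j-1,k)\in\pi$ with $k\ge r+j-1$. So $\sum_r|\lambda^{(r)}|=|\pi/S_3|$. \epf

At $p=0$ the first product in \eqref{ebd} is 1, and the second is the right hand side of \eqref{eaa} times the power of $q$ in the lemma. This proves the last sentence of the theorem.

From now on fix $p\ne0$, and let $\doteq$ mean equality up to a non-zero factor independent of $q$. By analytic continuation we may assume that $\eta$ is near 0. Set
\begin{gather*}
g(m)=f(m)f(-m),\qquad \beta_m=\frac{f(2m)}{f(-m)},\qquad\alpha_m=\beta_{-m},\\
\Phi(i,j)=\frac{\alpha_i\alpha_j+\beta_i\beta_j+\beta_i\alpha_j}{3f(i-j)}.
\end{gather*}
None of these vanishes at $\eta=0$.

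\begin{lem}
\label{ld}
We have
\begin{equation}
\alpha_m+\beta_m=\frac{[2m]}{[m]},\qquad
\alpha_m^2+\alpha_m\beta_m+\beta_m^2=\frac{g(0)\,[3m]}{g(m)\,[m]}.
\label{eea}
\end{equation}
If $i+j+k=0$, then $\Phi(i,j)=\Phi(j,k)=\Phi(-j,-i)$.
\end{lem}

{\it Proof.} Define $u$ by $q^u=p$. The function $[\,\cdot\,]$ is odd, and since $\theta(p^3z)=-\theta(z)/z$,
\begin{equation}
[m+u]=p^{-1/2}q^{-m/3}f(m),\qquad[m-2u]=-p^{-1}q^{2m/3}f(m).
\label{eeb}
\end{equation}
Let $\gamma_m=[2m]/[m]$. If $a+b+c=0$, the function $\gamma_t/([t-a][t-b][t-c])$ of $t$ is elliptic. Its residues add up to zero, so
\begin{equation*}
\gamma_a[b-c]+\gamma_b[c-a]+\gamma_c[a-b]=0.
\end{equation*}
Take $(a,b,c)=(i-u,j+u,k)$. By \eqref{eeb}, $\gamma_a=p^{-1/2}q^i\beta_i$ and $\gamma_b=p^{-1/2}q^{-j}\alpha_j$. After dividing by $p^{-1}q^{2(i-j)/3}$ we obtain
\begin{equation}
f(j-k)\beta_i+f(k-i)\alpha_j=f(i-j)\gamma_k.
\label{eec}
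\end{equation}
The case $i=0$ is the first formula in \eqref{eea}.

It follows that the left hand side of the second formula is $\gamma_m^2-g(2m)/g(m)$. As $g(m)=p[u+m][u-m]$, that formula is the instance
\begin{equation*}
[2m]^2[u+m][u-m]-[m]^2[u+2m][u-2m]=[u]^2[3m][m]
\end{equation*}
of Weierstrass' addition formula.

By \eqref{eec} and its cyclic shift $f(k-i)\beta_j+f(i-j)\alpha_k=f(j-k)\gamma_i$, we have
\begin{equation*}
f(j-k)(\gamma_i\alpha_j+\beta_i\beta_j)=f(i-j)(\alpha_j\alpha_k+\beta_j\gamma_k).
\end{equation*}
This says that $\Phi(i,j)=\Phi(j,k)$. The equality $\Phi(i,j)=\Phi(-j,-i)$ is clear from the definition. \epf

\subsection*{Specializing the parameters}
Define $r_k$ near 1 and $x_k$ near 0 by $\beta_k=r_kd(x_k)$ and $\alpha_k=r_kd(-x_k)$. Then $x_{-k}=-x_k$, $r_{-k}=r_k$ and $r_0=1$. Since $d(x)=\cos x+\sqrt3\sin x$, we get
\begin{equation}
w(x_i-x_j)=\frac{\Phi(i,j)}{r_ir_j}\,f(i-j),\qquad d(x_i)=\frac{1}{r_i}\,\frac{f(2i)}{f(-i)}.
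\label{eed}
\end{equation}

In the wedge of Lemma \ref{lc}, and in the hexagons of Proposition \ref{pa}, the strip numbers $(i,j,k)$ of all the unit triangles of one orientation add up to 0. Each lozenge contains one such triangle. By Lemma \ref{ld}, its factor $\Phi$ depends only on that triangle. So the product of the factors $\Phi$ is the same for all tilings. The same holds for the factors $r_k$, by the count of lozenges in a strip. In this way the weights \eqref{eed} reduce to the elliptic ones.

To record the factors, let $\widehat M_n$ and $\widehat M'_n$ be the counts for the two hexagons with lozenge weights $f(i-j)$, and set
\begin{equation*}
\varphi_k=\prod_{i=1}^{k-1}\Phi(i,k-i),\quad\varphi'_k=\Phi(k,0)\Phi(0,k),\quad
\Pi_n=\prod_{k=1}^n\varphi_k^6(\varphi'_k)^3,\quad R_n=r_1\cdots r_n.
\end{equation*}
By Lemma \ref{ld}, the $6k$ triples with sum 0 and largest absolute value $k$ contribute $\varphi_k^6(\varphi'_k)^3$. The extra strip of $M_n$ contributes $\varphi_{n+1}$, and the strip missing from $M'_n$ removes $\varphi_n\varphi'_n$. Hence
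\begin{equation*}
\TS_n=\frac{W_n\,\varphi_1\cdots\varphi_n}{R_n^n},\qquad
M_n\doteq\frac{\widehat M_n\Pi_n\varphi_{n+1}}{R_n^{6n+4}\,r_{n+1}^n},\qquad
M'_n\doteq\frac{\widehat M'_n\Pi_n\,r_n^{n+1}}{R_n^{6n+2}\,\varphi_n\varphi'_n}.
\end{equation*}
Furthermore, $3r_k^2=\alpha_k^2+\alpha_k\beta_k+\beta_k^2$ and $\rho_k=3w(x_k)w(-x_k)/(d(x_k)+d(-x_k))$. So \eqref{eea} gives
\begin{equation*}
r_k^2\doteq\frac{[3k]}{g(k)[k]},\qquad\rho_k\doteq\frac{g(k)\,\varphi'_k\,[k]}{r_k\,[2k]}.
\end{equation*}

Substitute all this into \eqref{eda}. Both sides acquire the factor $(\varphi_n\varphi_{n+1}\varphi'_{n+1})^2R_{n-1}^{-4}$. In addition, the left hand side acquires $r_n^{-2n-2}r_{n+1}^{-2n-4}$, and the right hand side $r_n^{-2n}r_{n+1}^{-2n-6}$. After cancelling, we are left with
\begin{equation}
\left(\frac{W_{n+1}}{W_{n-1}}\right)^2g(n)g(n+1)\frac{[n][n+1][3n+3]}{[3n][2n+2]^2}
\doteq\frac{\widehat M'_{n+1}(\widehat M'_n)^3}{\widehat M_n^3\,\widehat M_{n-1}}.
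\label{eee}
\end{equation}

\subsection*{Evaluating the hexagons}
Let
\begin{equation*}
P(n_1,n_2,n_3)=\prod_{i=1}^{n_1}\prod_{j=1}^{n_2}\prod_{k=1}^{n_3}\frac{[i+j+k-1]}{[i+j+k-2]}.
\end{equation*}
We use the elliptic MacMahon formula of Borodin, Gorin and Rains \cite[Appendix]{BGR}. Let $u_1+u_2+u_3=0$, let $B$ be the $n_1\times n_2\times n_3$ box, and write $\sigma=i_1+i_2+i_3$. In our notation the formula states that
\begin{multline*}
\sum_{\pi\subset B}\ \prod_{(i_1,i_2,i_3)\in\pi}\ \prod_{r=1}^3\frac{[u_r+\sigma-3i_r-1]}{[u_r+\sigma-3i_r+1]}\\
=P(n_1,n_2,n_3)\prod_{(i_1,i_2,i_3)\in B}\ \prod_{r=1}^3\frac{[u_r+\sigma-2i_r-1]}{[u_r+\sigma-2i_r]},
\end{multline*}
where $\pi$ runs over plane partitions. Shift $(u_1,u_2,u_3)$ by $(u,u,-2u)$ and apply \eqref{eeb}. The powers of $q$ cancel, so the formula remains true with $f$ in place of every bracket that contains some $u_r$.

With the lozenge weights $f(i-j)$, adding a cube replaces three weights $f(v_r+1)$ by $f(v_r-1)$, where $v_1+v_2+v_3=0$. So, for suitable $u_r$, the left hand side is our count divided by the weight of the empty plane partition. In the latter, the lozenges lying in the families $r+1$ and $r+2$ have weights $f(u_r+i+j-1)$, for $1\le i\le n_{r+1}$ and $1\le j\le n_{r+2}$. The product over $i_r$ on the right telescopes, and our count is
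\begin{equation*}
P(n_1,n_2,n_3)\prod_{r=1}^3\prod_{i=1}^{n_{r+1}}\prod_{j=1}^{n_{r+2}}f(u_r+i+j-1-n_r).
\end{equation*}
These arguments are halfway between those for the empty and the full plane partition, which the central symmetry interchanges. So for each $r$ their mean is the difference of the mean strip numbers of the two families involved. For our hexagons these differences are $0$, $\frac12$ and $-\frac12$. Collecting factors, we get
\begin{align*}
\widehat M_n&\doteq P(n+1,n+1,n)\prod_{m=1}^ng(m)^{3(n-m)+2},\\
\widehat M'_n&\doteq P(n,n,n+1)\prod_{m=1}^ng(m)^{3(n-m)+1}.
\end{align*}

\subsection*{End of the proof}
Write $[m]!=[1][2]\cdots[m]$. From the definition of $P$,
\begin{align*}
\frac{P(n+1,n+1,n)}{P(n,n,n+1)}&=\frac{[n]!\,[3n+1]!}{[2n]!\,[2n+1]!},\\
\frac{P(n+1,n+1,n+2)}{P(n+1,n+1,n)}&=\frac{[n]!\,[n+1]!\,[3n+2]!\,[3n+3]!}{([2n+1]!\,[2n+2]!)^2}.
\end{align*}
Using these, the right hand side of \eqref{eee} becomes a constant multiple of
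\begin{equation*}
\Bigg(\tau_n\prod_{m=1}^{n-1}g(m)\Bigg)^2g(n)g(n+1)\frac{[n][n+1][3n+3]}{[3n][2n+2]^2},
\qquad\tau_n=\frac{[n-1]!\,[3n]!\,[3n+2]}{[2n-1]!\,[2n+1]!}.
\end{equation*}
All the functions involved are analytic in $\eta$, so we may take square roots:
\begin{equation}
\frac{W_{n+1}}{W_{n-1}}\doteq\tau_n\prod_{m=1}^{n-1}g(m).
\label{eef}
\end{equation}

The right hand side of \eqref{ebd} satisfies the same recurrence. Indeed, from $n-1$ to $n+1$ its first product is multiplied by $f(0)\prod_{m=1}^{n-1}g(m)$. In its second product, the factors with a given $k$ telescope to $\prod_{i=1}^k[i+2k-1]/[2i+k-2]$, and the cases $k=n$ and $k=n+1$ multiply to $\tau_n$. We have $W_0=1$, and $W_1=[2]/[1]$ by \eqref{eea}. So \eqref{eef} shows that \eqref{ebd} holds up to a factor $\kappa_n$ independent of $q$.

At $\eta=0$ every tiling has weight $f(0)^{n(n-1)/2}$, which is also the value of the first product in \eqref{ebd}. Moreover $[a]/[b]$ tends to $a/b$. Hence $\kappa_n$ does not depend on $p$ either. Letting $p\to0$ and using Lemma \ref{lc}, we see that \eqref{eaa} holds up to the factor $\kappa_n$. Both sides of \eqref{eaa} equal 1 at $q=0$, so $\kappa_n=1$. \epf

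\section{Concluding remarks}

We have seen that three cyclic symmetry classes of plane partitions are given by characters once each orbit of strips has its own parameter. For the totally symmetric class, the character is a factor of the count of all tilings of a nearly regular hexagon. This reduces the $q$-TSPP theorem to MacMahon's $q$-enumeration, and its elliptic generalization to the elliptic MacMahon formula.

Theorem \ref{ta} does not cover the two cyclic classes that involve a reflection perpendicular to the lattice lines, because such a reflection does not preserve our weights. It would be interesting to find the right parameters for these two classes, and to see whether Theorem \ref{tb} extends to the hexagons with a bowtie removed studied in \cite{Ciu}.

\end{document}
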